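# Non-trivial Floyd boundary does not imply relative hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Olshanskii, Osin and Sapir asked whether a finitely generated group with non-trivial Floyd boundary must be hyperbolic relative to proper subgroups. We give a finitely presented torsion-free counterexample, valid for all polynomial and stretched exponential Floyd functions. We also give a finitely generated counterexample for every Floyd function, including the exponential ones.

## 1. Introduction

A *Floyd function* is a non-increasing summable function $f:\mathbb Z_{\ge0}\to\mathbb R_{>0}$ with $\inf_n f(n+1)/f(n)>0$. Let $G$ be a group with finite generating set $S$ and word length $|\cdot|$. Give each edge $\{g,gs\}$ of the Cayley graph the length $f(\min(|g|,|gs|))$. The completion of $G$ in the resulting path metric is compact, and the added points form the *Floyd boundary* $\partial_f(G,S)$ [Fl]. The boundary is *non-trivial* if it has at least three points. Throughout, *relatively hyperbolic* means hyperbolic relative to a finite collection of proper subgroups.

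Gerasimov [Ge2] proved that a non-elementary relatively hyperbolic group has non-trivial Floyd boundary for $f(n)=\lambda^n$ with $\lambda<1$ close to $1$. Olshanskii, Osin and Sapir asked about the converse.

**Problem** [OOS, Problem 7.11]. Suppose that a finitely generated group has non-trivial Floyd boundary. Is it relatively hyperbolic?

**Previous results.** A group with non-trivial Floyd boundary acts on it as a convergence group and contains a non-abelian free subgroup (Karlsson [Ka]). All its asymptotic cones have cut points [OOS]. Yang [Ya] showed that a positive answer is equivalent to a conjecture on geometrically finite actions on Floyd boundaries. Levcovitz [Le] proved that thick groups have trivial Floyd boundary, which excludes most familiar candidates for a counterexample.

In the negative direction, Das and Mj [DM] constructed a non-relatively hyperbolic group with geodesic rays that are Floyd separated when only quasigeodesic paths are allowed. Its Floyd boundary is nevertheless trivial. As recently as [MY], relatively hyperbolic groups were the most general class known to have non-trivial Floyd boundary.

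We answer the problem negatively.

**Theorem A.** *There is a finitely presented torsion-free group $G$ that is not relatively hyperbolic, such that $\partial_f(G,S)$ is non-trivial for every finite generating set $S$ and every Floyd function $f$ with*
$$\log(1/f(n))=o(n/\log n).$$

This includes the classical function $(1+n)^{-2}$, and $\exp(-n^\alpha)$ for all $0<\alpha<1$. By [Le], $G$ is a finitely presented group that is neither relatively hyperbolic nor thick in the sense used there.

**Theorem B.** *For every Floyd function $f$ there is a group $G$ with a finite generating set $S$ such that $\partial_f(G,S)$ is non-trivial and $G$ is not relatively hyperbolic.*

The pair $(G,S)$ in Theorem B must depend on $f$ (Section 5). We do not decide whether a finitely presented counterexample exists for an exponential Floyd function.

**Method.** We start from the approach of Gerasimov and Potyagailo [GP], which builds on [Ge1, Tu2]. They treat relative hyperbolicity as a convergence action that is cocompact on pairs. They verify this cocompactness by showing that any two distinct points are a *uniform* distance apart in some translate of a quotient Floyd metric.

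We use this criterion as an obstruction. A non-trivial Floyd boundary requires some points to be separated, but requires no uniformity. We join two points by finer and finer chains, whose consecutive points cannot be uniformly separated in any convergence action. An action that is cocompact on pairs must then collapse the chains. At the same time, we construct a Floyd-Lipschitz function that separates their ends.

## 2. Three lemmas

Both examples are amalgams $G=W*_KP$. The countable group $W$ carries the geometry. The group $P$ makes prescribed elements of $K$ short.

**Lemma 1.** *Let $G=W*_KP$ with $P$ infinite. Let $U:W\to\mathbb R$ be constant on each coset $wK$ and take at least three values.*

(a) *$U$ extends to a function $u:G\to\mathbb R$ such that $u(gs)=u(g)$ whenever $s\in P$, and whenever $s\in W$ and $g\notin W$.*

(b) *Let $S$ be a finite generating set of $G$. If $|u(gs)-u(g)|\le Cf(|g|)$ for all $g\in G$ and $s\in S$, then $\partial_f(G,S)$ is non-trivial.*

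*Proof.* (a) In the Bass–Serre tree, the geodesic from the vertex $W$ to the vertex $gP$ first visits a vertex $wP$, for a unique $wK\in W/K$. Put $u(g)=U(w)$. If $s\in W$ and $g\notin W$, then $gP$ and $gsP$ are both adjacent to $gW\ne W$, so they determine the same coset $wK$.

(b) The function $u$ is Lipschitz for the Floyd metric, so it extends continuously to the completion. Each coset $gP$ is infinite. It therefore accumulates at a boundary point, where the extension has value $u(g)$. ∎

The next lemma is the embedding construction of Higman, Neumann and Neumann [HNN], with lengths recorded.

**Lemma 2.** *Let $K$ be generated by elements $z_w$, indexed by distinct positive words $w$ in letters $b_1,\dots,b_d$. Then $K$ embeds in an infinite group $P_1$ with $d+2$ generators in which $|z_w|\le4|w|+4$. If $K$ is torsion-free, so is $P_1$. If $K$ is recursively presented on the $z_w$, then $P_1$ is recursively presented.*

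*Proof.* In $K*F(a,b_1,\dots,b_d)$ put $a_w=waw^{-1}$. The $a_w$ freely generate a free group. So do the $z_wa_w$, as one sees by killing $K$. Let $P_1$ be the HNN extension with relations $\sigma^{-1}a_w\sigma=z_wa_w$. Then $z_w=\sigma^{-1}a_w\sigma a_w^{-1}$. All the assertions follow, with generators $a,b_1,\dots,b_d,\sigma$. ∎

We use the following standard facts. A finitely generated relatively hyperbolic group that is not virtually cyclic acts on its Bowditch boundary $T$, a compact metrizable space, without a global fixed point [Bo2]. The action is cocompact on pairs of distinct points [Tu2, Theorem 1C]; see also [GP, §1]. It is a convergence action: every sequence of distinct elements has a subsequence $g_n$, and points $a,b$, such that $g_n\to a$ locally uniformly on $T\setminus\{b\}$. Moreover [Tu1, Bo1]:

- If $a\ne b$, then $g_n$ is loxodromic for large $n$.
- An element of infinite order is either loxodromic or parabolic. A parabolic element has exactly one fixed point.
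- A loxodromic element generates a finite-index subgroup of its centralizer, and shares no fixed point with a parabolic element.

**Lemma 3 (uniform separation).** *Let $G$ be finitely generated and relatively hyperbolic. Suppose $G$ contains $P=P'\times\mathbb Z$ with $P'$ infinite. Then some $p\in T$ is fixed by $P$ but not by $G$, and there is a number $\nu$ with the following property.*

*For all distinct $x,y\in Gp$ there are disjoint sets $V_x\ni x$, $V_y\ni y$ and a set $E\subset G$ with $|E|\le\nu$, such that*
$$gV_y\subset V_x\quad(g\in G_x\setminus E),\qquad gV_x\subset V_y\quad(g\in G_y\setminus E).$$
*In particular, the stabilizers satisfy $|G_x\cap G_y|\le\nu$.*

*Proof.* The factor $\mathbb Z$ has infinite index in its centralizer, so its generator is parabolic. Its fixed point $p$ is fixed by $P$. No loxodromic element fixes a point of $Gp$.

Fix a metric on $T$. By cocompactness on pairs, there is $\varepsilon>0$ such that every pair of distinct points has a translate whose points are at least $2\varepsilon$ apart. Let $E_0$ consist of those $g$ that fix some $x\in Gp$ but do not map $T\setminus B(x,\varepsilon)$ into the open ball $B(x,\varepsilon)$.

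We claim that $E_0$ is finite. Otherwise take distinct $g_n\in E_0$, with corresponding fixed points $x_n$. We may assume that $x_n\to x$ and that $g_n\to a$ locally uniformly off $b$. No $g_n$ is loxodromic, so $a=b$. Since $g_nx_n=x_n$, we also have $x=a$. For large $n$, therefore, $g_n$ maps $T\setminus B(a,\varepsilon/2)$ into $B(a,\varepsilon/2)$, and $B(a,\varepsilon/2)\subset B(x_n,\varepsilon)$. This contradicts the choice of $g_n$.

Put $\nu=|E_0|$. Given $x\ne y$, choose $\gamma$ with $d(\gamma x,\gamma y)\ge2\varepsilon$. Take $V_x=\gamma^{-1}B(\gamma x,\varepsilon)$, $V_y=\gamma^{-1}B(\gamma y,\varepsilon)$ and $E=\gamma^{-1}E_0\gamma$. ∎

## 3. Proof of Theorem A

We use generators $h_0,h_1,\dots$ and infinitely many pentagonal relations. All but finitely many of these will either define a new generator or follow from earlier relations by means of a dodecahedron. This way of obtaining a finite presentation is in the spirit of Bestvina–Brady Morse theory [BB].

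### 3.1. Faces and solids

A *face* is a pentagon whose sides are oriented and labelled by letters $h_j$. The index $j$ is the *level* of the side. The *type* of a face is the word of length five, not necessarily reduced, read around it from a chosen vertex in a chosen direction. Different faces may have the same type.

A *solid* is a dodecahedron with oriented labelled edges, whose facets are identified with twelve distinct faces, respecting labels and edge orientations. To *derive* a face is to create it together with a solid containing it whose other eleven faces already exist.

For $j\ge2$ put $r(j)=\lfloor j^{1/8}\rfloor-1$, so that $0\le r(j)\le j-2$.

**Proposition 4.** *There is a computable sequence of faces and solids, created in stages $j=1,2,\dots$, with the following properties.*

**(P1)** *Stage 1 creates finitely many faces, with levels in $\{0,1\}$, including one with all levels $0$. Stage $j\ge2$ creates $O(j)$ faces and solids, with levels in $[r(j),j]$.*

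**(P2)** *The first face of stage $j\ge2$, called the defining face, has type $h_j^{-1}h_{j-1}^4$. All other faces of that stage are derived.*

**(P3)** *Stage $j\ge2$ creates a face of type $h_j^{-1}h_{r(j)}^4$. For every $k\ge0$ there is a face of type $h_k^{-1}h_{k+1}^4$. The number of faces of type $h_k^{-1}h_kh_k^{-1}h_kh_k^{-1}$ tends to infinity with $k$.*

**(P4)** *For each face or solid there is $k$ such that all its edges have level at least $k$, and at most one has level greater than $k+1$.*

**(P5)** *The bipartite incidence graph of faces and solids has girth at least $12$.*

*Proof.* Put $Q=11\cdot4^6$, $\Delta=2Q+3$ and $N=22\Delta^9$. A *batch* is a set of $N$ faces of one type. A *$k$-kit* consists of one batch for each of the $4^5$ types in $h_k^{\pm1},h_{k+1}^{\pm1}$.

Stage 1 creates a $0$-kit. At the start of stage $j\ge2$ we have a current $k$-kit for each $k\le j-2$. We do the following.

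1. Create the defining face.

2. Derive a batch of each type having one letter $h_j^{\pm1}$ and four letters $h_{j-1}^{\pm1}$. For each derivation use a dodecahedron with one edge of level $j$ and all others of level $j-1$. The two facets at that edge are the new face and the most recently created face. Draw the other ten faces from the $(j-2)$-kit.

3. Derive a $(j-1)$-kit. For each derivation, put the desired type on one facet and label all remaining edges $h_{j-1}$. Every other facet has at most one side of level $j$. So it can be drawn from the $(j-2)$-kit or from the batches of item 2.

4. For $k=j-2,j-3,\dots,r(j)$ in turn, derive a face of type $h_j^{-1}h_k^4$. Place it and the face of type $h_j^{-1}h_{k+1}^4$ just obtained (initially the defining face) on two facets meeting along their $h_j$-side. Label the remaining edges $h_k$, and draw the other ten faces from the $k$-kit.

5. For each $r(j)\le k\le j-2$, derive a new $k$-kit. Put each desired type on one facet, label the remaining edges $h_k$, and draw eleven faces from the current $k$-kit. The new kit then becomes the current one.

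Properties (P1)–(P4) follow directly. For the last assertion of (P3), note that the $k$-kit is renewed at every stage $j$ with $k+2\le j<(k+2)^8$.

It remains to make the draws so that (P5) holds. Each batch is drawn from during at most one stage, for at most $4^6N$ solids, and hence at most $QN$ times. Call a face *eligible* if it has so far been drawn fewer than $2Q$ times. Every batch always has at least $N/2$ eligible faces.

We draw only eligible faces. Apart from draws, a face occurs in at most three solids: the one that derives it, and those where its use is prescribed in items 2 and 4. So all degrees in the incidence graph are at most $\Delta$.

When forming a solid, take the prescribed face first, if there is one. Draw each further face at distance at least $10$, in the current incidence graph, from the faces already chosen. Distances between faces are even, so this excludes at most ten balls of radius $8$. These contain at most $10\Delta^9<N/2$ faces, so the draw is possible. Every cycle through the new solid then has length at least $12$. Always taking the first admissible choice makes the construction computable. ∎

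### 3.2. The group

Truncate all vertices of the faces and solids. A face becomes a decagon, with five labelled sides and five new arcs called *corners*. A solid acquires twenty triangles bounded by corners. Start with disjoint oriented segments $h_0,h_1,\dots$, glue the truncated faces to them according to the labels, and glue in the truncated solids. This gives a connected 3-complex $\Sigma$. In $\Sigma$ and its covers, *edge* and *side* will refer only to labelled segments, and never to corners.

Let $\widehat\Sigma$ be obtained by identifying all vertices of $\Sigma$, and put $W=\pi_1\widehat\Sigma$. Then $W$ is the free product of $\pi_1\Sigma$ and a free group. It is generated by the $h_j$ and the corners. It has one relator for each triangle, and a relator
$$x_1z_1x_2z_2x_3z_3x_4z_4x_5z_5 \tag{1}$$
for each face of type $x_1\cdots x_5$ with corners $z_1,\dots,z_5$.

We show in §3.3 that $\Sigma$ is aspherical, so $W$ is torsion-free. Let $K\le W$ be generated by the corners. The relations that hold among the corners in $W$ are recursively enumerable. Number the corners in order of creation, and index the $i$-th by the binary expansion of $i$. Lemma 2 embeds $K$ in a finitely generated, recursively presented, torsion-free group $P_1$.

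Every such group embeds in a finitely presented torsion-free group, by the torsion-preserving form of Higman's embedding theorem [Ch, Theorem 2.2]. Choose such an embedding $P_1\le P'$, and define
$$P=P'\times\mathbb Z,\qquad G=W*_KP.$$
The group $G$ is torsion-free, being an amalgam of torsion-free groups.

**Finite presentation.** We obtain $G$ from $P$ by adding the generators $h_j$ and the relators (1), with corners written as words in the generators of $P$. The triangle relators already hold in $P$. The boundary of a solid is a sphere, so the relator of a derived face follows from eleven earlier face relators and twenty triangle relators. By induction, all derived relators can be discarded. The defining faces then eliminate $h_2,h_3,\dots$. Only $h_0,h_1$ and the finitely many relators of stage 1 remain. Thus $G$ is finitely presented.

**Word lengths.** Let $S$ consist of $h_0,h_1$ and a finite generating set of $P$. By (P1), there are $O(j^2)$ corners by the end of stage $j$. By Lemma 2 they have length $O(\log(j+1))$. Hence (P3) gives, for some constant $C_0$,
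$$|h_j|\le4|h_{r(j)}|+C_0\log j\qquad(j\ge2).$$
Since $r(j)<j^{1/8}$, induction gives $|h_j|=O(\log j)$ for $j\geq2$. A face or solid having an edge of level at most $\kappa$ is created before stage $(\kappa+2)^8$. Therefore:

**(P6)** *If a face or solid has an edge of level at most $\kappa$, then all its edges and corners represent elements of $G$ of length $O(\log(\kappa+2))$.*

### 3.3. The universal cover

The *link* $\Lambda_j$ of the edge $h_j$ is a graph. It has a vertex for each side of a face labelled $h_j$. It has an arc for each edge of a solid labelled $h_j$, joining the two corresponding sides. By (P1) it is finite.

The arcs at a side of a face $F$ correspond bijectively to the solids containing $F$. So a cycle of length $\ell$ in $\Lambda_j$ gives a closed non-backtracking walk of length $2\ell$ in the incidence graph. By (P5), $\Lambda_j$ has girth at least $6$.

We construct finite complexes $Y_0\subset Y_1\subset\cdots$ mapping to $\Sigma$, where $Y_0$ is a copy of any one face, with five distinct sides. Call an edge *complete* if its link maps isomorphically to the corresponding $\Lambda_j$. We maintain the following condition:

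> The link of every incomplete edge is a tree of diameter at most $3$, mapped injectively to $\Lambda_j$.

Call the edges and faces of $Y_n$ *old*. We obtain $Y_{n+1}$ in three steps. In each attachment, everything outside the attaching locus is new.

**Step 1.** For each old face $F$, attach along $F$ a copy of every solid that contains the image of $F$ and is not yet present at $F$.

Complete edges are unaffected. The link of an incomplete old edge gains pendant arcs and becomes a tree of diameter at most $5$. Its map to $\Lambda_j$ is locally injective, hence injective by the girth bound. Each new face contains at most one old edge, since two facets of a dodecahedron share at most one edge.

**Step 2.** For each old edge $e$ and each vertex of $\Lambda_j$ missing from its link, attach a copy of the corresponding face along $e$.

**Step 3.** For each old edge $e$ and each arc of $\Lambda_j$ missing from its link, attach a copy of the corresponding solid along the two faces at the ends of that arc.

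Neither of these two faces is old, because old faces received all their solids in Step 1. They come from different attachments in Steps 1 and 2, and contain no old edge except $e$. So they meet exactly in $e$, and the attachment affects no other old edge.

All old edges are now complete. After Step 2, the link of a new edge is a vertex or a single arc. Step 3 adds pendant arcs to it, and those at a given vertex correspond to distinct solids of $\Sigma$. The result is a tree of diameter at most $3$, mapped locally injectively and hence injectively. An edge created in Step 3 has a single arc as its link. So the condition is maintained.

All edges of $Y=\bigcup Y_n$ are complete, so $Y\to\Sigma$ is a covering. Each attachment glues a disc or a ball along a contractible subcomplex. Thus $Y$ is contractible, and is the universal cover of $\Sigma$.

Every face containing a side of $Y_0$ lies in $Y_1$. By construction it shares only one side with $Y_0$, unless it is $Y_0$. The initial face was arbitrary, so **distinct faces of $Y$ share at most one edge.**

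Since $\pi_1\Sigma\to W$ is injective, a lift of $Y$ to the universal cover of $\widehat\Sigma$ is injective on cells of positive dimension. We use it to regard edges of $Y$ as edges of the Cayley graph of $W$. By completeness, any lifted face containing an edge of $Y$ belongs to $Y$.

**Lemma 5.** *If $F\ne F'$ are faces of $\Sigma$ of the same type, then for each $i$ their $i$-th corners represent distinct elements of $W$.*

*Proof.* Suppose these corners are equal in $W$, and lift $F$ to $Y$. Some lift of $F'$ then contains both sides adjacent to the $i$-th corner of this lift of $F$. It belongs to $Y$, so two distinct faces of $Y$ share two edges. This is impossible. ∎

### 3.4. The group is not relatively hyperbolic

Suppose it is, and take $p$ and $\nu$ from Lemma 3. Let $h=h_k$, and suppose that $q=hp\ne p$. Take $V_p,V_q,E$ for this pair. A face of type $h^{-1}hh^{-1}hh^{-1}$ gives
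$$h=z_1\,(hz_2h^{-1})\,z_3\,(hz_4h^{-1})\,z_5.$$
Here the $z_i$ fix $p$, and the two bracketed elements fix $q$.

Suppose none of the first four factors lies in $E$. Applied from right to left, they send $z_5p=p$ successively into $V_q,V_p,V_q,V_p$. Hence $q\in V_p$, a contradiction. So one of those four factors lies in $E$. By Lemma 5 there are at most $4\nu$ faces of this type.

By (P3), it follows that $h_k$ fixes $p$ for all large $k$. A face of type $h_k^{-1}h_{k+1}^4$ shows that $h_k\in\langle P,h_{k+1}\rangle$. By downward induction every $h_k$ fixes $p$. Then $G$ fixes $p$, contrary to Lemma 3.

### 3.5. A decaying cocycle

We define a real function $\omega$ on the oriented edges of $Y$ whose signed sum around every face is zero. On each face or solid, this amounts to giving a potential on the vertices of the *untruncated* pentagon or dodecahedron, up to an additive constant.

Choose $Y_0$ with all levels $0$, and place one of its vertices at $1\in W$. Give its untruncated pentagon the potential $0,1,2,1,0$ in cyclic order. We extend $\omega$ over one attached face or solid $D$ at a time. Define a subgraph $\Phi$ of the untruncated $D$, and a number $\theta$, as follows.

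| Attachment | $\Phi$ | $\theta$ |
|---|---|---|
| Step 1 | the boundary of the attaching face | $2/3$ |
| Step 2 | the attaching edge | $2/3$ |
| Step 3 | the octagon bounding the two attaching faces | $1$ |

A potential $\varphi$ is already determined on exactly the vertices of $\Phi$.

**Lemma 6.** *Suppose an embedded path of $m$ new edges of $D$ joins two distinct vertices of $\Phi$ and has no other vertex in $\Phi$. If these vertices are at distance $d$ in $\Phi$, then $\theta(m-1)\ge d$.*

*Proof.* In Step 2 we have $m=4$ and $d=1$. For the other steps, describe the dodecahedral graph by vertices $u_i,v_i$ ($i\bmod10$) and edges $u_iu_{i+1}$, $u_iv_i$, $v_iv_{i+2}$. By symmetry it suffices to check one facet and one pair of adjacent facets.

The outer neighbours of the facet $v_0v_2v_4v_6v_8$ are distinct and pairwise non-adjacent. So in Step 1 we have $m\ge4$ and $d\le2$.

The two facets at $u_0v_0$ are bounded by the octagon $u_8u_9u_0u_1u_2v_2v_0v_8$. The edges leaving it are
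$$u_8u_7,\quad u_9v_9,\quad u_1v_1,\quad u_2u_3,\quad v_2v_4,\quad v_8v_6.$$
Their outer ends are distinct, so $m\ge3$. In the complement of the octagon, two outer ends are within distance $2$ only if they are cyclically consecutive in this list. Thus $m\le4$ implies $d\le2$. If $m\ge5$, use $d\le4$. ∎

Put $c=11/10$. Write $\operatorname{lev}e$ for the level of $e$, and $t_+=\max(t,0)$. Define
$$L(i)=\max_{e\in\Phi}\;c^{-(i-\operatorname{lev}e)_+}\,|\omega(e)|.$$
Assign to each new edge $e'$ of $D$ the length $\theta cL(\operatorname{lev}e')$.

Take $k$ as in (P4) for $D$. Then $L(k)=\max_\Phi|\omega|$ and $cL(k+1)\ge L(k)$. So all new edges, with at most one exception, have length at least $\theta L(k)$. A path as in Lemma 6 therefore has length at least $dL(k)$, which bounds the difference of $\varphi$ at its ends.

Consequently $\varphi$ is 1-Lipschitz for the path pseudometric $\rho$ defined by the new edges, where $\rho$ may take the value $\infty$. Extend it by McShane's formula
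$$\varphi(v)=\min_{x\in\Phi}\big(\varphi(x)+\rho(x,v)\big).$$
This extends $\omega$ over $D$. Every new edge $e'$ has a *predecessor* $e\in\Phi$ with
$$|\omega(e')|\le\theta c\cdot c^{-(\operatorname{lev}e'-\operatorname{lev}e)_+}\,|\omega(e)|. \tag{2}$$

Now let $e$ be any edge of $Y$, with initial vertex $w\in W$. Following predecessors gives a chain $e_0,\dots,e_n=e$ with $e_0$ in $Y_0$. Let $\kappa$ be the largest level in this chain.

The predecessor of an edge created in Step 3 was created in Step 1 or 2. So at least half of the factors $\theta$ along the chain equal $2/3$. The positive increments of the level sum to at least $\kappa$. Since $\frac23c^4<1$, inequality (2) gives
$$|\omega(e)|\le(2/3)^{n/2}c^{\,n}c^{-\kappa}\le c^{-(n+\kappa)}.$$
Consecutive edges of the chain lie in a common face or solid. By (P6), the length of $w$ in $G$ satisfies
$$|w|\le C_1(n+1)\log(\kappa+2).$$
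Put $t=n+\kappa+2$. Then $|w|\le C_1t\log t$, so $t$ is at least a constant multiple of $|w|/\log(|w|+2)$. Hence there are $C,\eta>0$ with
$$|\omega(e)|\le C\exp\Big(-\frac{\eta|w|}{\log(|w|+2)}\Big). \tag{3}$$

Extend $\omega$ by zero to the rest of the Cayley graph of $W$, including all corners. A lifted face either belongs to $Y$ or has no edge in $Y$. So $\omega$ sums to zero around every relator, and is the differential of a function $U:W\to\mathbb R$. This function is constant on the cosets $wK$, and takes three values on $Y_0$.

Let $u$ be its extension from Lemma 1(a). By (3),
$$|u(gs)-u(g)|\le C\exp\Big(-\frac{\eta|g|}{\log(|g|+2)}\Big)\qquad(g\in G,\ s\in S).$$
The same estimate holds for any other finite generating set, with different $C$ and $\eta$: the new generators are words of bounded length, and the two word metrics are bi-Lipschitz equivalent. If $\log(1/f(n))=o(n/\log n)$, the right side is $O(f(|g|))$. Lemma 1(b) completes the proof of Theorem A. ∎

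## 4. Proof of Theorem B

To reach exponential decay we use large finite subgroups whose elements are all short. As in Dunwoody's inaccessible group [Du], the construction involves an infinite chain of growing finite groups.

Choose $\lambda\in(0,1)$ with $f(n)\ge f(0)\lambda^n$ for all $n$. Choose an even integer $M\ge4$ with $M^{-1/1296}\le\lambda$, and put $m_k=M^{3^k}$ for $k\ge0$.

### 4.1. A tree of finite blocks

For each $k\ge0$ we define a finite group $A_k$ acting on a finite graph $\Theta_k$ with vertex set $B_k$.

Let $A_0$ be a finite group with elements $s,s',t$ such that $s,s'$ generate $A_0$, and no non-empty reduced word of length at most $M$ in $s,s',t$ is trivial. To obtain it, note that $x^2,y^2,xy$ freely generate a subgroup of $F(x,y)$. The group $F(x,y)$ is residually a finite 3-group, and the images of $x^2,y^2$ generate each of its finite 3-group quotients. Let $\Theta_0$ be the Cayley graph of $A_0$ with respect to $s,s',t$.

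For $k\ge1$ put
$$Z_k=\mathbb Z/m_k,\qquad C_k=Z_1\times\dots\times Z_{k-1},\qquad A_k=C_k\times Z_k\times Z_k.$$
Let $\Theta_k$ consist of two disjoint $m_k$-cycles, with vertices $a_k(i)$ and $b_k(i)$ for $i\in Z_k$. The element $(\gamma,x,y)$ rotates the $a$-cycle by $x$ and the $b$-cycle by $y$.

Form a graph of groups with vertex groups $A_0,A_1,\dots$. It has one edge from $A_k$ to $A_{k+1}$ for each $A_k$-orbit of edges of $\Theta_k$. We match a representative of that orbit with an ordered pair in $B_{k+1}$:

| Edge of $\Theta_0$ | Edge of $\Theta_k$, $k\ge1$ | Matching pair in $B_{k+1}$ |
|---|---|---|
| $(1,t)$ | $(b_k(0),b_k(1))$ | $(b_{k+1}(0),a_{k+1}(0))$ |
| $(1,s)$ and $(1,s')$ | $(a_k(0),a_k(1))$ | $(a_{k+1}(0),a_{k+1}(m_{k+1}/2))$ |

The edge group is the stabilizer in $A_k$ of the representative edge. It is trivial for $k=0$, and naturally isomorphic to $C_k\times Z_k$ for $k\ge1$. We identify it with the factor $C_{k+1}$ of $A_{k+1}$, which acts trivially on $B_{k+1}$.

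Let $W$ be the fundamental group, with the first row of the table as maximal tree. Let $\mathcal T$ be the Bass–Serre tree, with base vertices $v_k$. The vertex $wv_k$, of *level* $k$, carries a *block* $wB_k\subset W\times_{A_k}B_k$. Each edge of $\mathcal T$ matches an ordered pair in one block with an ordered pair in the adjacent block. This is well defined because the edge group fixes both pairs pointwise. The edges of $\mathcal T$ going up from $wv_k$ correspond bijectively to the edges of $w\Theta_k$.

Let $X$ be the $W$-set obtained by gluing all blocks along these pairs. We orient the stable letters so that, in $X$, each sends its representative edge to the matching pair. Let $o\in X$ be the image of $1\in B_0$. Then $o=b_k(0)$ for all $k\ge1$. Put
$$g_0=1,\qquad g_1=t,\qquad g_{k+1}=(0,0,1)\in A_k\quad(k\ge1).$$
Then $g_ko=a_k(0)$ for $k\ge1$. In particular $W$ acts transitively on $X$. Let $K$ be the stabilizer of $o$.

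### 4.2. The group and its word lengths

For each $k\ge0$, list the following elements of $K$:

- $g_{k+1}^{-1}\tau g_k$, for each stable letter $\tau$ from level $k$ to level $k+1$;
- if $k\ge1$, all $(\gamma,x,0)\in A_k$, and all $g_k^{-1}(0,0,y)g_k$ with $(0,0,y)\in A_k$;
- the $k$-th term of a fixed enumeration of $K$.

This list has at most $M^{2\cdot3^k}$ entries. Index them by distinct positive words of length $2\cdot3^k$ in $M$ letters. Lemma 2 embeds $K$ in a finitely generated group $P_1$ in which each entry of the $k$-th list has length at most $12\cdot3^k$. Define
$$P=P_1\times\mathbb Z,\qquad G=W*_KP.$$
Let $S$ consist of the generators of $P_1$, a generator of $\mathbb Z$, and the non-trivial elements of $A_0$.

Let $\ell_k$ be the largest $S$-length of an element of $A_k$. Then $\ell_0=1$. Since $g_k\in A_{k-1}$ for $k\geq1$, we have $\ell_k\le2\ell_{k-1}+24\cdot3^k$. It follows that
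$$\ell_k\le72\cdot3^k,\qquad|\tau|\le108\cdot3^k \tag{4}$$
for each stable letter $\tau$ from level $k$ to level $k+1$. In particular $S$ generates $G$.

### 4.3. The group is not relatively hyperbolic

Suppose it is, and take $p,\nu$ from Lemma 3. Since $K\subset P$, the formula $\pi(wo)=wp$ defines a $W$-equivariant map on $X$. The group $C_k$ fixes $B_k$ pointwise, and $|C_k|>\nu$ for large $k$. So $\pi$ is constant on $B_k$ for large $k$.

If $k\geq1$ and $\pi$ is constant on the $a$-cycle of level $k+1$, the second row of the table gives $\pi(a_k(0))=\pi(a_k(1))$. By equivariance, $\pi$ is constant on the $a$-cycle of level $k$. Descending to level 1 and using the table once more, we get $sp=s'p=p$. Hence $G=\langle P,s,s'\rangle$ fixes $p$, a contradiction.

### 4.4. An exponentially decaying function

We define $\varphi:X\to[0,1]$ block by block, moving away from $v_0$ in $\mathcal T$. On $B_0$ put
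$$\varphi(z)=\min\big(1,\,2d_{\Theta_0}(1,z)/M\big).$$
This takes at least three values, and changes by at most $2/m_0$ along each edge.

Suppose we enter a block of level $k$ through a pair $(x,y)$, on which $\varphi$ is already defined. If we enter from below, let $\Theta$ be the graph of this block. If we enter from above, let $\Theta$ be that graph with the edge $xy$ removed. In both cases $d_\Theta(x,y)\ge m_k/2$, allowing the value $\infty$. Define
$$\varphi(z)=\varphi(x)+\big(\varphi(y)-\varphi(x)\big)\min\big(1,\,2d_\Theta(x,z)/m_k\big).$$
This agrees with the given values. Since $\mathcal T$ is a tree, we obtain a well-defined function on $X$.

The oscillation of $\varphi$ on the new block is $|\varphi(x)-\varphi(y)|$. Along each edge of $\Theta$ the function changes by at most $2/m_k$ times this amount. So the oscillation never increases as we move away from $v_0$. Each step from level $k$ up to level $k+1$ multiplies it by at most $2/m_k\le M^{-3^k/2}$.

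Let $w\in W$. Suppose the geodesic from $v_0$ to $wv_0$ makes $n_k$ steps from level $k$ up to level $k+1$. It makes the same number of steps from level $k+1$ down to level $k$. Put $R=\sum_kn_k3^k$. The oscillation on $wB_0$ is at most $M^{-R/2}$.

The normal form along this geodesic writes $w$ as an element of $A_0$ followed by one factor for each step. Each factor consists of at most one stable letter or its inverse, and an element of the next vertex group. By (4), a step between levels $k$ and $k+1$ contributes length at most $108\cdot3^k+72\cdot3^{k+1}=324\cdot3^k$. Hence $|w|\le1+648R$.

Put $U(w)=\varphi(wo)$. For $g\in A_0$, both $wo$ and $wgo$ lie in $wB_0$. Therefore
$$|U(wg)-U(w)|\le M^{-R/2}\le\lambda^{648R}\le\lambda^{|w|-1}\le\frac{f(|w|)}{\lambda f(0)}.$$
By Lemma 1, $\partial_f(G,S)$ is non-trivial. This proves Theorem B. ∎

## 5. The dependence on $f$ is necessary

**Proposition 7.** *If $\sum_{g\in G}f(|g|)<\infty$ and $\partial_f(G,S)$ is non-trivial, then $G$ has infinitely many ends, and so is relatively hyperbolic.*

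*Proof.* Take distinct boundary points $\xi,\zeta$, and let $u$ be the Floyd distance from $\xi$. For $0<t<u(\zeta)$, both $\{g:u(g)<t\}$ and its complement in $G$ are infinite. The integral over $t$ of the number of edges joining these two sets is at most the total Floyd length of all edges, which is finite. So for some $t$ there are only finitely many such edges, and $G$ has more than one end.

By [Ka], $G$ is not virtually cyclic, so it has infinitely many ends. By Stallings' theorem it splits non-trivially over a finite subgroup, and it is hyperbolic relative to the vertex groups. ∎

The summability hypothesis holds for $f(n)=\lambda^n$ whenever $\lambda<1/(2|S|)$. Thus no single pair $(G,S)$ is a counterexample for all Floyd functions.
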